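# Graphs of large chromatic number in which every path spans a nearly bipartite subgraph

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erdős and Hajnal asked whether every graph of sufficiently large chromatic number has an odd cycle whose vertices span a subgraph of large chromatic number. As a first step, Gyárfás conjectured in 1997 that graphs in which every path spans a 3-colourable subgraph have bounded chromatic number. We disprove the conjecture and so answer the question in the negative. More strongly, for every odd cycle $C$ there are graphs of arbitrarily large fractional chromatic number in which every path spans a subgraph with a homomorphism to $C$. In contrast, the corresponding question for paths and the Hall ratio has a positive answer.

## 1. Introduction

All graphs are finite and simple. A path or cycle $Q$ in a graph $G$ *spans* the induced subgraph $G[V(Q)]$.

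A graph is 2-colourable exactly when it has no odd cycle, and much work has asked how far the odd cycles of a graph control its chromatic number. Their *lengths* do control it. Erdős and Hajnal [5] bounded $\chi(G)$ in terms of the longest odd cycle. Gyárfás [7] proved that $\chi(G)\le 2t+2$ if $G$ has $t$ odd cycle lengths, and Ma and Ning [13] completed the determination of $\chi(G)$ for $t=2$. See [11, 12] for further results.

Erdős and Hajnal asked whether it is enough to control the subgraphs that the odd cycles span (see [4, 8, 9]).

**Problem (Erdős and Hajnal).** Is there a function $f$ such that $\chi(G)\le f(r)$ whenever every odd cycle of $G$ spans an $r$-colourable subgraph?

The first nontrivial case is $r=3$. Gyárfás proposed the following weakening of that case [8, Conjecture 2], [9, Conjecture 8].

**Conjecture (Gyárfás).** There is a constant $c$, perhaps $c=4$, such that $\chi(G)\le c$ whenever every path of $G$ spans a 3-colourable subgraph.

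**Previous results.** Let $r(G)$ be the largest chromatic number of a subgraph spanned by a path of $G$. To our knowledge, the best previous bounds are the following.

- Randerath and Schiermeyer [16] proved $\chi(G)\le r(G)\log_{8/7}n$ for $n$-vertex graphs.
- Cameron and Clow [2] constructed graphs with $r(G)\le r$ and $\chi(G)\ge\lfloor 3r/2\rfloor-1$.
- For $r(G)=3$, the largest known chromatic number was 4 (see [2]).

**New results.** We settle both the problem and the conjecture.

**Theorem 1.** *For all positive integers $k,\ell,m$ there is a graph $G$ with fractional chromatic number $\chi_f(G)>k$ such that, for any paths $P_1,\dots,P_m$ in $G$, the induced subgraph $G[V(P_1)\cup\dots\cup V(P_m)]$ has a homomorphism to the cycle $C_{2\ell+1}$.*

**Corollary 2.**

(a) *There are graphs of arbitrarily large chromatic number in which every path and every cycle spans a 3-colourable subgraph. Thus Gyárfás's conjecture is false, and $f(r)$ does not exist for any $r\ge3$.*

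(b) *For a fixed graph $H$, the graphs in which every path spans a subgraph with a homomorphism to $H$ have bounded chromatic number if and only if $H$ is bipartite.*

*Proof.* For (a), take $\ell=m=1$. We have $\chi\ge\chi_f$, and the vertex set of a cycle is the vertex set of a path. For (b), if $H$ contains $C_{2\ell+1}$, apply Theorem 1. If $H$ is bipartite, the graphs in question have no odd cycle. ∎

The *Hall ratio* $\rho(G)$ is the maximum of $|V(H)|/\alpha(H)$ over the nonempty induced subgraphs $H$ of $G$. It satisfies $\rho\le\chi_f\le\chi$. Our second result shows that $\chi_f$ cannot be replaced by $\rho$ in Theorem 1.

**Theorem 3.** *Every nonempty graph $G$ has a path that spans a subgraph of Hall ratio greater than $\rho(G)/3$.*

**Outline.** The graph in Theorem 1 is built by iterating one operation. We arrange copies of the previous graph in a rooted tree, and add new vertices joined to some of the vertices along each branch. This layout comes from the twincut graphs of Bonnet, Bourneuf, Duron, Geniet, Thomassé and Trotignon [1], a variant of Zykov's construction. The key fact is that, in any one copy, a path can visit the subtrees below only a bounded number of vertices, however large the copy is. So only a few vertices of each copy need prescribed colours.

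To keep these prescriptions compatible, each of our graphs carries a homomorphism to an expander of large girth, which also determines the new edges. Large girth lets us colour the subgraphs spanned by paths (Sections 3 and 4). Expansion makes the fractional chromatic number large (Sections 5 and 6). The only nonelementary input is Friedman's theorem on random lifts.

**Notation.** Fix $\ell\ge1$ and put $C=C_{2\ell+1}$, with vertex set $\mathbb Z/(2\ell+1)\mathbb Z$. A set of vertices in a graph is *scattered* if any two of them are at distance greater than $12\ell$. We write $e_F(W)$ for the number of edges of $F[W]$.

## 2. A tower of expanders

A *random $N$-lift* of a graph $H$ has vertex set $V(H)\times[N]$. For each edge $xy$ of $H$ it has an independent, uniformly random perfect matching between $\{x\}\times[N]$ and $\{y\}\times[N]$. The adjacency spectrum of a lift contains that of $H$, with multiplicities. The remaining eigenvalues are called *new*.

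**Theorem (Friedman [6]).** *Let $H$ be a fixed connected $d$-regular graph with $d\ge3$, and let $\gamma>0$. With probability tending to 1 as $N\to\infty$, every new eigenvalue of a random $N$-lift of $H$ has absolute value at most $(2d\sqrt{d-1})^{1/2}+\gamma$.*

Stronger bounds are known [15], but we do not need them.

**Lemma 4.** *For every $\varepsilon\in(0,1)$ there are an integer $d\ge3$ and graphs $F_0,F_1,\dots$ such that, for every $i$:*

(a) *there is a homomorphism $F_{i+1}\to F_i$ whose fibres all have the same size;*

(b) *$F_i$ has maximum degree at most $d$ and no cycle of length at most $i$;*

(c) *with $n=|V(F_i)|$, every $W\subseteq V(F_i)$ satisfies*
$$2e_{F_i}(W)\ge dn\big((|W|/n)^2-\varepsilon\big).\tag{1}$$

*Proof.* Choose $d\ge 3$ so large that $\theta:=2d^{3/4}\le\varepsilon d/2$. We construct connected $d$-regular graphs $H_i$ in which all eigenvalues except the largest have absolute value at most $\theta$. The graph $F_i$ will be a spanning subgraph of $H_i$ that omits less than an $\varepsilon/2$ fraction of its edges. Start with $H_0=F_0=K_{d+1}$.

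Given $H_i$ and $F_i$, take a random $N$-lift of $H_i$. With probability $1-o(1)$ its new eigenvalues have absolute value at most $\theta<d$, and then it is connected. A given sequence of $t\ge3$ distinct vertices forms a cycle with probability at most $(N-t)^{-t}$. There are at most $(N|V(H_i)|)^t$ such sequences, so the expected number of cycles of length at most $i+1$ is $O(1)$ as $N\to\infty$. By Markov's inequality, with probability $1-o(1)$ there are at most $\sqrt N$ of them.

Let $H_{i+1}$ be a lift with both properties. To obtain $F_{i+1}$, keep the edges lying over edges of $F_i$, and then delete an edge from each cycle of length at most $i+1$. The omitted fraction of edges grows by $O(N^{-1/2})$, so it stays below $\varepsilon/2$ when $N$ is large. This gives (a) and (b).

For (c), write the indicator vector of $W$ as $(|W|/n)\mathbf 1+g$, where $g\perp\mathbf 1$ and $\|g\|^2\le n$. The eigenvalue bound gives
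$$2e_{H_i}(W)\ge d|W|^2/n-\theta n\ge d|W|^2/n-\varepsilon dn/2 .$$
Since $F_i$ omits at most $\varepsilon dn/4$ edges of $H_i$, (1) follows. ∎

## 3. Consistent lists

A *consistent assignment* on a graph $F$ gives each vertex $x$ a nonempty list $\lambda(x)\subseteq V(C)$, so that whenever $x$ and $x'$ are adjacent, every element of $\lambda(x)$ is adjacent in $C$ to some element of $\lambda(x')$. This is the standard notion of arc consistency (see [10]). The constant assignment $\lambda\equiv V(C)$ is always consistent.

The next lemma fixes the colours on a scattered set of any size, while respecting the old lists on a small set.

**Lemma 5.** *Let $m\ge1$ and let $F$ have no cycle of length at most $8\ell m$. Let $Y\subseteq V(F)$ be scattered, let $U\subseteq V(F)$ satisfy $|U|\le m$, and let $\lambda$ be a consistent assignment on $F$. Then there is a consistent assignment $\lambda'$ on $F$ such that*
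$$|\lambda'(y)|=1\ \text{ for all }y\in Y,\qquad \lambda'(u)\subseteq\lambda(u)\ \text{ for all }u\in U.$$

*Proof.* An *ear* of a set $K\subseteq V(F)$ is a path of length at least 2 whose two ends are in $K$ and whose other vertices are outside $K$.

*Step 1. There is a set $K_0\supseteq U$ that induces a forest and has no ear of length at most $8\ell$.*

Start with $U$. As long as the current set has an ear of length at most $8\ell$, add the vertices of such an ear. After $j\le m$ additions the set has at most $m+j(8\ell-1)\le8\ell m$ vertices, so it induces a forest. Each of these additions therefore joins two different components and reduces the number of components. Since $F[U]$ has at most $m$ components, the process stops after at most $m-1$ additions.

*Step 2. There is a set $K\supseteq U\cup Y$ that induces a forest and has no ear of length at most $4\ell$.*

Call $y\in Y$ *near* if its distance to $K_0$ is at most $4\ell$. For near $y$, let $P_y$ be a shortest path from $y$ to $K_0$. For every other $y\in Y$, let $P_y$ be the single vertex $y$. Put
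$$K=K_0\cup\bigcup_{y\in Y}V(P_y).$$
The paths $P_y$ are induced. Since $Y$ is scattered, any two of them are at distance greater than $4\ell$. At most one vertex of $P_y-K_0$ has a neighbour in $K_0$, and it has only one such neighbour because $K_0$ has no ear of length 2. Hence $F[K]$ is a forest.

Suppose that $Q$ is an ear of $K$ of length at most $4\ell$. By Step 1, some end $v$ of $Q$ is outside $K_0$, say $v\in V(P_y)$. The other end is not on any other $P_{y'}$, by the distance bound. It is not on $P_y$, since that would give a cycle of length at most $8\ell$. So it lies in $K_0\setminus V(P_y)$. Now $y$ must be near, since otherwise $v=y$ and $Q$ joins $y$ to $K_0$. Then $Q$, together with the part of $P_y$ from $v$ to $K_0$, is an ear of $K_0$ of length at most $8\ell$. This contradicts Step 1.

*Step 3. The new lists.*

Since $F[K]$ is a forest and $\lambda$ is consistent, we can colour each component outwards from a root. This gives a homomorphism $\varphi:F[K]\to C$ with $\varphi(x)\in\lambda(x)$ for all $x\in K$.

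For $z\in V(F)$, let $t(z)$ be the distance from $z$ to $K$, possibly infinite. We need two facts.

- If $t(z)\le2\ell$, then $z$ has a unique nearest vertex $\kappa(z)$ in $K$. Indeed, shortest paths to two different nearest vertices would together contain an ear of length at most $4\ell$.
- No edge $zz'$ has $1\le t(z)=t(z')<2\ell$. If $\kappa(z)\ne\kappa(z')$, such an edge gives an ear of length less than $4\ell$. If $\kappa(z)=\kappa(z')$, it gives an odd closed walk, and hence a cycle, of length less than $4\ell$.

For $a\in V(C)$, let $\Gamma_t(a)=\{a-t,a-t+2,\dots,a+t\}$ be the set of ends of walks of length $t$ from $a$ in $C$. Since $C$ is odd, $\Gamma_{2\ell}(a)=V(C)$. Define
$$\lambda'(z)=\begin{cases}\Gamma_{t(z)}\big(\varphi(\kappa(z))\big)&\text{if }t(z)\le2\ell,\\ V(C)&\text{otherwise.}\end{cases}$$
For $z\in K$ we have $\lambda'(z)=\{\varphi(z)\}\subseteq\lambda(z)$, so the requirements on $Y$ and $U$ hold.

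It remains to check consistency on each edge $zz'$, in both directions. If $z,z'\in K$, it holds because $\varphi$ is a homomorphism. If $t(z),t(z')\ge2\ell$, both lists are $V(C)$. In the remaining case, the second fact lets us assume that $t(z)=t$ and $t(z')=t+1\le2\ell$. Then $\kappa(z)=\kappa(z')$ by the first fact. So the two lists are $\Gamma_t(a)$ and $\Gamma_{t+1}(a)$ for some $a$, and every element of either has a neighbour in the other. ∎

## 4. An operation that keeps paths colourable

An *$F$-graph* is a nonempty graph $G$ together with a homomorphism $\pi:G\to F$. We call $\pi(v)$ the *type* of $v$.

**Definition.** An $F$-graph $G$ is *$m$-tame* if the following holds. Let $S$ be the union of the vertex sets of at most $m$ paths of $G$, not necessarily disjoint. Let $X\subseteq S$ with $|X|\le m$, and let $\lambda$ be a consistent assignment on $F$. Then there is a homomorphism $\psi:G[S]\to C$ with $\psi(v)\in\lambda(\pi(v))$ for all $v\in X$.

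Three properties are immediate.

- **(T1)** A one-vertex $F$-graph is $m$-tame for every $m$.
- **(T2)** A disjoint union of $m$-tame $F$-graphs is $m$-tame.
- **(T3)** If $\sigma:F\to F'$ is a homomorphism, then an $m$-tame $F$-graph is an $m$-tame $F'$-graph under $\sigma\circ\pi$. This holds because $\lambda\circ\sigma$ is consistent on $F$ whenever $\lambda$ is consistent on $F'$.

**The operation.** Let $B$ be an $F$-graph, let $Y\subseteq V(F)$, and let $h\ge1$ be an integer. A *word* is a sequence of at most $h$ vertices of $B$. Every word counts as a prefix of itself. The $F$-graph $T(B,Y,h)$ is defined as follows.

1. Every nonempty word is a vertex. Its type is the type of its last letter.
2. For every word $s$ of length less than $h$, including the empty word, and every edge $vv'$ of $B$, join $sv$ to $sv'$. Thus $B_s=\{sv:v\in V(B)\}$ induces a copy of the $F$-graph $B$.
3. For every word $w$ of length $h$ and every $y\in Y$, add a *branch vertex* $b_{w,y}$ of type $y$. Join it to every nonempty prefix of $w$ whose type is adjacent to $y$ in $F$.

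There are no other edges. The type map is a homomorphism to $F$ by construction. We write $A_s$ for the set of nonempty prefixes of a word $s$.

**Lemma 6.** *Let $F$ have no cycle of length at most $8\ell m$, and let $Y\subseteq V(F)$ be scattered. If $B$ is a $3mh$-tame $F$-graph, then $G=T(B,Y,h)$ is $m$-tame.*

*Proof.* For a word $s$, let $D_s$ consist of the words having $s$ as a proper prefix, together with the branch vertices $b_{w,y}$ for which $s$ is a prefix of $w$. By construction,
$$\text{every neighbour of }D_s\text{ outside }D_s\text{ lies in }A_s.\tag{2}$$
If $|s|<h$, then $D_s$ is the disjoint union of $B_s$ and the sets $D_u$ with $u\in B_s$.

Let $S$, $X$ and $\lambda$ be as in the definition of $m$-tameness. Call a nonempty word $u$ *active* if $D_u\cap S\ne\emptyset$.

**Claim.** *For every word $s$ with $|s|<h$, the set $S\cap B_s$ is the union of the vertex sets of at most $mh$ paths of $G[B_s]$, and at most $2mh$ vertices of $B_s$ are active.*

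To prove this, delete $A_s$ from each of the paths that make up $S$. Since $|A_s|\le h-1$, this leaves at most $mh$ paths. By (2), each is contained in $D_s$ or disjoint from it. Let $Q$ be one that is contained in $D_s$.

Let $u\in B_s$. Since $A_u=A_s\cup\{u\}$, (2) shows that every edge of $Q$ leaving $D_u$ ends at $u$. Hence every maximal subpath of $Q$ inside $D_u$ contains an end of $Q$: otherwise it would be both preceded and followed on $Q$ by $u$. It follows that $Q$ meets at most two of the sets $D_u$ with $u\in B_s$. It also follows that the vertices of $Q$ in $B_s$ form a subpath of $Q$, possibly empty. Summing over $Q$ proves the claim.

Apply Lemma 5 with $U=\pi(X)$ to obtain $\lambda'$. For each word $s$ with $|s|<h$, let $X_s$ be the set of vertices of $S\cap B_s$ that are active or belong to $X$. Then $|X_s|\le2mh+m\le3mh$. By the claim and the tameness of $B$, there is a homomorphism $\psi_s:G[S\cap B_s]\to C$ with
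$$\psi_s(u)\in\lambda'(\pi(u))\quad\text{for all }u\in X_s.$$
Let $\psi$ agree with $\psi_s$ on each $S\cap B_s$. For each branch vertex $b_{w,y}\in S$, let $\psi(b_{w,y})$ be the unique element of $\lambda'(y)$.

To see that $\psi$ is a homomorphism, we need only check edges $ub_{w,y}$ of $G[S]$. Here $u$ is a prefix of $w$, so $b_{w,y}\in D_u\cap S$ and $u$ is active. Thus $\psi(u)\in\lambda'(\pi(u))$. Since $\pi(u)$ is adjacent to $y$, consistency shows that $\psi(u)$ has a neighbour in $\lambda'(y)=\{\psi(b_{w,y})\}$, as required.

Finally, every $v\in X$, whether a word or a branch vertex, satisfies $\psi(v)\in\lambda'(\pi(v))\subseteq\lambda(\pi(v))$. ∎

## 5. The operation obstructs fractional colourings

Recall that $\chi_f(G)\le k$ if and only if some random independent set of $G$ contains each vertex with probability at least $1/k$. Equivalently, the vertices can be assigned events of probability at least $1/k$ in a finite probability space, with adjacent vertices receiving disjoint events. We refine this by recording how much of the space each type uses.

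**Definition.** A *$(p,a)$-colouring* of an $F$-graph $G$ consists of a finite probability space $(\Omega,\mu)$, an event $c(v)$ for each $v\in V(G)$, and an event $L(x)$ for each $x\in V(F)$, such that:

- $c(u)\cap c(v)=\emptyset$ for every edge $uv$ of $G$;
- $\mu(c(v))\ge p$ and $c(v)\subseteq L(\pi(v))$ for every $v\in V(G)$;
- $\sum_{x\in V(F)}\mu(L(x))\le a|V(F)|$.

The next lemma gains a fixed amount in $a$ at an arbitrarily small cost in $p$.

**Lemma 7.** *Let $d,\varepsilon>0$, and let $F$ be an $n$-vertex graph in which every vertex set $W$ satisfies (1). Let $Y_1,\dots,Y_q$ partition $V(F)$ into scattered sets, some possibly empty. Let $a\ge0$, let $p,\delta,\eta>0$, and let $h$ be an integer, where*
$$p^2\ge2\varepsilon,\qquad q\delta\le d\varepsilon,\qquad h>n/\eta.$$
*If an $F$-graph $B$ has no $(p,a)$-colouring, then the disjoint union $G$ of $T(B,Y_1,h),\dots,T(B,Y_q,h)$ has no $(p+\eta,a+\delta)$-colouring.*

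*Proof.* Suppose that $(\Omega,\mu,c,L)$ is a $(p+\eta,a+\delta)$-colouring of $G$. Fix one part $Y=Y_j$ and work in $T(B,Y,h)$. For a word $s$ and $x\in V(F)$, put
$$M_s(x)=\bigcup_{u\in A_s,\ \pi(u)=x}c(u),\qquad \Phi(s)=\sum_{x\in V(F)}\mu(M_s(x)).$$
Then $M_s(x)\subseteq L(x)$ and $0\le\Phi(s)\le n$. For $u\in B_s$ we have
$$\Phi(u)-\Phi(s)=\mu\big(c(u)\setminus M_s(\pi(u))\big).$$

Start with $s$ empty. While $|s|<h$ and some $u\in B_s$ has $\Phi(u)\ge\Phi(s)+\eta$, replace $s$ by such a $u$. Since $h\eta>n$, this stops at a word $s$ with $|s|<h$. For this word,
$$\mu\big(c(u)\cap M_s(\pi(u))\big)\ge(p+\eta)-\eta=p\quad\text{for all }u\in B_s.$$
The events $c(u)\cap M_s(\pi(u))$ and $M_s(x)$ therefore form a $(p,\Phi(s)/n)$-colouring of the copy of $B$ on $B_s$. By hypothesis, $\Phi(s)>an$. Hence
$$\sum_{x\in V(F)}\mu\big(L(x)\setminus M_s(x)\big)<\delta n.\tag{3}$$

Extend $s$ to any word $w$ of length $h$, and put $I(y)=c(b_{w,y})$ for $y\in Y$. Then $I(y)\subseteq L(y)$ and $\mu(I(y))\ge p$. If $x\in N_F(y)$, then $b_{w,y}$ is adjacent to every vertex of type $x$ in $A_s$, so $I(y)\cap M_s(x)=\emptyset$. Each vertex of $F$ has at most one neighbour in the scattered set $Y$. Thus (3) gives
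$$\sum_{y\in Y}\ \sum_{x\in N_F(y)}\mu\big(I(y)\cap L(x)\big)<\delta n.\tag{4}$$

Doing this for each part $Y_j$ defines $I(y)$ for every $y\in V(F)$. Sum (4) over the parts and use $I(x)\subseteq L(x)$ to obtain
$$\sum_{y\in V(F)}\ \sum_{x\in N_F(y)}\mu\big(I(y)\cap I(x)\big)<q\delta n\le d\varepsilon n.\tag{5}$$

Now choose $\omega\in\Omega$ according to $\mu$, and let $W=\{y\in V(F):\omega\in I(y)\}$. The left side of (5) equals $\mathbb E[2e_F(W)]$. Since $\mathbb E|W|\ge pn$, inequality (1) and convexity give
$$\mathbb E[2e_F(W)]\ge dn(p^2-\varepsilon)\ge d\varepsilon n.$$
This contradicts (5). ∎

## 6. Proof of Theorem 1

Given $k$ and $\ell$, put $p_0=1/(2k)$ and $\varepsilon=p_0^2/2$. Take $d$ and $F_0,F_1,\dots$ from Lemma 4, and set
$$q=d^{12\ell+1},\qquad J=\left\lceil\frac{q}{d\varepsilon}\right\rceil,\qquad \delta=\frac1J,\qquad \eta=\frac{p_0}{J}.$$
Each vertex of $F_i$ has fewer than $q$ other vertices within distance $12\ell$. By greedy colouring, $V(F_i)$ can therefore be partitioned into $q$ scattered sets. Note that $q,J,\delta,\eta$ depend only on $k$ and $\ell$.

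We prove the following statement by induction on $j=0,1,\dots,J$.

> $(\ast_j)$ For all $i\ge0$ and all $m\ge1$, there is an $m$-tame $F_i$-graph with no $(p_0+j\eta,\ j\delta)$-colouring.

For $j=0$, take a single vertex. It is $m$-tame by (T1). It has no $(p_0,0)$-colouring because $p_0>0$.

Assume $(\ast_j)$ with $j<J$, and let $i$ and $m$ be given. Make the following choices, in order.

1. Put $i'=\max\{i,8\ell m\}$ and $F=F_{i'}$. Partition $V(F)$ into scattered sets $Y_1,\dots,Y_q$.
2. Choose an integer $h>|V(F)|/\eta$.
3. Apply $(\ast_j)$ with $i'$ and $3mh$. This gives a $3mh$-tame $F$-graph $B$ with no $(p_0+j\eta,j\delta)$-colouring.

Let $G$ be the disjoint union of $T(B,Y_1,h),\dots,T(B,Y_q,h)$. By Lemma 6 and (T2), $G$ is an $m$-tame $F$-graph. By Lemma 7, it has no $(p_0+(j+1)\eta,(j+1)\delta)$-colouring as an $F$-graph.

Composing the maps in Lemma 4(a) gives a homomorphism $\sigma:F\to F_i$ whose fibres have equal size. Regard $G$ as an $F_i$-graph through $\sigma$. It is $m$-tame by (T3). Any $(p,a)$-colouring of $G$ as an $F_i$-graph gives a $(p,a)$-colouring of $G$ as an $F$-graph: replace $L$ by $L\circ\sigma$, which leaves the average of $\mu(L(x))$ unchanged. This proves $(\ast_{j+1})$.

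Finally, apply $(\ast_J)$ with $i=0$ and the given $m$. We obtain an $m$-tame $F_0$-graph $G$ with no $(1/k,1)$-colouring. If $\chi_f(G)\le k$, then taking $L\equiv\Omega$ would give such a colouring. Hence $\chi_f(G)>k$. Tameness, with $X=\emptyset$ and $\lambda\equiv V(C)$, shows that the vertices of any $m$ paths induce a subgraph with a homomorphism to $C_{2\ell+1}$. ∎

## 7. Proof of Theorem 3

We use Pósa's rotation lemma [14] in the following standard form: *if $P$ is a longest path in a nonempty graph $H$, then there is a nonempty set $R\subseteq V(P)$ such that fewer than $2|R|$ vertices outside $R$ have a neighbour in $R$.*

Let $\rho=\rho(G)$, and choose an induced subgraph $H$ with $|V(H)|=\rho\,\alpha(H)$. Take $P$ and $R$ in $H$ as above. Let $Z$ consist of $R$ and its neighbours in $H$, so that $|Z|<3|R|$. There are no edges between $R$ and $V(H)\setminus Z$. Therefore
$$\frac{|V(H)|}{\rho}=\alpha(H)\ge\alpha(H[R])+\alpha(H-Z)\ge\alpha(H[R])+\frac{|V(H)|-|Z|}{\rho}.$$
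It follows that $\alpha(H[R])\le|Z|/\rho<3|R|/\rho$. Since $R\subseteq V(P)$, the subgraph spanned by $P$ has Hall ratio greater than $\rho/3$. ∎

In particular, the graphs in Theorem 1 have Hall ratio less than $6+3/\ell$. Graphs with bounded Hall ratio and unbounded fractional chromatic number were first found by Dvořák, Ossona de Mendez and Wu [3].

## 8. Two questions

The graphs in Theorem 1 have no odd cycle shorter than $2\ell+1$, but they contain many 4-cycles. Does the problem of Erdős and Hajnal have a positive answer for graphs with no 4-cycle?

The claim in Lemma 6 uses the fact that a path has only two ends. Does every graph of sufficiently large chromatic number contain a tree of maximum degree at most 3 whose vertices induce a subgraph of large chromatic number?
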